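\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title[A dislocation and several disclinations in a thin sheet]{Energy bounds for a dislocation and for several disclinations in a thin elastic sheet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an edge dislocation with Burgers vector of length $b$, in a sheet of thickness $h\le b$ and of any size, has energy at most $Ch^2(\log(2+b/h))^\gamma$ with $\gamma<1$. The setting is three-dimensional nonlinear elasticity. This disproves the logarithmic scaling law conjectured by Kupferman, Maor and Padilla-Garza. We also prove that a F\"oppl--von K\'arm\'an sheet with finitely many disclinations has minimal energy of order $h^2|\log h|$, far below the order $h^{5/3}$ expected from ridges. Both results follow from a quantitative $h$-principle.
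\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setup and previous work}
Cut a flat sheet open along a ray. Removing a sector and regluing produces a disclination. Inserting a half-strip of width $b$ produces an edge dislocation. The resulting sheet has no stress-free configuration, and one asks how its least elastic energy depends on its thickness $h$. Throughout, the boundary is free and self-intersections are allowed.

For one disclination a smoothed cone has the optimal scaling, $h^2|\log h|$. This was proved by Olbermann \cite{O1,O2}, and extended to inserted sectors in \cite{KMP}. We treat the next two cases.

The first is a single dislocation. Nelson and Peliti \cite{NP} and Seung and Nelson \cite{SN} predicted that buckling keeps its energy bounded as the radius $R$ of the sheet grows. Kupferman \cite{K} showed that, if no stretching is allowed, the bending energy diverges like $\log R$. For a three-dimensional model with $R=1$ and $h\le b<1/2$, Kupferman, Maor and Padilla-Garza \cite[Theorem 1.2]{KMP} proved
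\begin{equation}\label{eq:kmp}
C^{-1}h^2\le\inf E\le C\min\{b^2,\ h^2\log(1/b)\}.
\end{equation}
They conjectured that $h^2\log(1/b)$ is the correct order when $b=h^\beta$ with $0<\beta<1$.

The second is a sheet with several disclinations, the standard model for fullerenes and virus shells. Here the defects are expected to be joined by ridges of energy $h^{5/3}$ \cite{WL,LMN}. Gladbach and Olbermann \cite{GO} analyzed such ridges under a convexity assumption, and left the unconstrained problem open.

We show that both expected scaling laws fail.

\subsection{Statement of results}
Let $0<h\le b<R\le\infty$, and let $\theta$ be the polar angle of $x'\in\R^2$. Set
\[
\Omega=\{b<|x'|<R\}\times(-h/2,h/2),\qquad P=\id+\frac b{2\pi}\,e_2\otimes D\theta .
\]
The energy of $Y\in W^{1,2}_{\rm loc}(\Omega;\R^3)$ is
\[
E_{b,h,R}(Y)=\frac1h\int_\Omega\dist^2(DY\,P^{-1},SO(3))\det P\,dx .
\]
Up to a rotation and the normalization of volume, this is the functional in \eqref{eq:kmp}.

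\begin{theorem}\label{thm:1}
There are absolute constants $\gamma<1$ and $C$ such that, for all $0<h\le b<R\le\infty$,
\[
\inf E_{b,h,R}\le Ch^2\big(\log(2+b/h)\big)^\gamma .
\]
In particular, $\inf E_{b,h,1}=o(h^2\log(1/b))$ as $h\to0$ with $b=h^\beta$, $0<\beta<1$.
\end{theorem}

The best earlier bound that is uniform in $R$ is $Cb^2$. Some unbounded factor next to $h^2$ is necessary, by \cite{K} and the convergence to the bending model (see \cite[Section 1.2]{KMP}). We do not determine its true growth.

Next let $p_1,\dots,p_n\in B_1$ be distinct, $\Delta_i\in(0,1)$, and $\hat x_i=(x-p_i)/|x-p_i|$. For $(u,v)\in W^{1,2}(B_1;\R^2)\times W^{2,2}(B_1)$ set
\[
I_h(u,v)=\int_{B_1}\Big|2\sym Du+Dv\otimes Dv+\sum_i\Delta_i^2\,\hat x_i^\perp\otimes\hat x_i^\perp\Big|^2+h^2|D^2v|^2\,dx .
\]
For $n=1$ and $p_1=0$ this is the F\"oppl--von K\'arm\'an energy of \cite{O1}.

\begin{theorem}\label{thm:2}
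There is $C$, depending on the $p_i$ and $\Delta_i$, such that for small $h$
\[
C^{-1}h^2|\log h|\le\inf I_h\le Ch^2|\log h| .
\]
\end{theorem}

Both upper bounds come from a general statement. Let $\Sigma$ be a flat surface whose charts differ by translations. We consider locally Lipschitz maps $z=(w,v):\Sigma\to\R^2\times\R$. The field $w$ may be multivalued, provided its branches differ by infinitesimal rigid motions. The \emph{slack} of $z$ is
\[
\cS z=-2\sym Dw-Dv\otimes Dv ,
\]
and $z$ is \emph{exact} where $\cS z=0$ almost everywhere.

\begin{definition}
A \emph{$\Lambda$-scale} is a pair $(d,a)$ with the following properties. The function $d:\Sigma\to[0,\infty)$ is $1$-Lipschitz, and $B(\xi,d(\xi))$ is a Euclidean disc for every $\xi$ in $U=\{d>0\}$. The function $a:U\to(0,\infty)$ is measurable and satisfies $\Lambda^{-1}\le a/a(\xi)\le\Lambda$ on $B(\xi,d(\xi)/2)$. A map $z$ is \emph{$\Lambda$-slack} on $U$ if there
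\[
\Lambda^{-1}a^2\id\le\cS z\le\Lambda a^2\id,\qquad|D^2v|\le\Lambda a/d,\qquad|D\cS z|\le\Lambda a^2/d .
\]
\end{definition}

For a field $F$ and an open set $V$, put
\[
[F]_{h,V}^2=\inf_G\int_V|DG|^2+h^{-2}|F-G|^2,\qquad J_h(V)=\int_{V\cap U}\frac{a^2}{d^2}\log\Big(2+\frac dh\Big).
\]
Let $V^*$ be the union of the balls $B(\xi,d(\xi)/2)$ with $\xi\in V\cap U$.

\begin{theorem}\label{thm:3}
Let $z$ be $\Lambda$-slack on $U$, with $a+|Dv|\le L_0$ there. Then there is a map $\hat z$, exact on $U$, such that $\hat z-z$ is single-valued and Lipschitz and vanishes outside $U$. For all $h>0$ and all open $V$,
\[
\|D(\hat z-z)\|_{L^\infty}\le C,\qquad[D(\hat z-z)]^2_{h,V}\le CJ_h(V^*),\qquad C=C(\Lambda,L_0).
\]
\end{theorem}

Thus slack is removed at the price of one logarithm, and this price is paid only on $U$.

\subsection{Scientific context}
Lower bounds of order $h^{5/3}$ for a ridge are known when boundary conditions keep it under tension \cite{V,CM}. They do not apply to our construction, in which the ends of every ridge are pushed inwards. Conti and Dondl \cite{CD} proved a lower bound $h^2|\log h|$ for clamped cones, by following the area enclosed by the Gauss map across scales. The Gauss image of the wrinkle that carries our dislocation is long but very thin, so there is no conflict with their argument either.

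Several ingredients below are adapted from earlier work. Piecewise affine isometries were used for energy bounds by Conti and Maggi \cite{CM}. The one in Lemma \ref{lem:ori} is a variant of the construction of Burago and Zalgaller \cite{BZ}, on a net in general position as in \cite{BWY}. Formula \eqref{eq:pert} is the usual ansatz for a Nash corrugation \cite{N}. The passage to nonlinear isometries in Lemma \ref{lem:cay} uses the sum and the difference of two isometric maps, as in the work of Pogorelov \cite{P} and Minty \cite{M}.

\subsection{$h$-principle and rigidity}
In a $W^{2,2}$ isometry the normal is constant along straight rulings. The slopes of order one that a dislocation forces near its core therefore reach the outer boundary, and this is the source of the logarithm in \cite{K}. At positive thickness, rulings can end in a region with slack. Ending them all at once costs $h^2\log(b/h)$.

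We instead concentrate the large slopes in one long wrinkle, and lower its maximal slope in about $1/s$ steps of size $s$. A step costs only $s^2h^2\log(b/h)$, because the energy is quadratic in the slope. The pieces of wrinkle between the steps cost $s^{-A}h^2$, without a logarithm. Optimizing in $s$ gives Theorem \ref{thm:1}.

\subsection{Notation and plan of the paper}
We write $f\simeq g$ if $cg\le f\le Cg$, and we omit $V$ when $V=\Sigma$. If $F_h$ is a mollification of $F$ at a scale comparable to $h$, then
\begin{equation}\label{eq:mol}
\int|DF_h|^2+h^{-2}|F-F_h|^2\le C[F]_{h,V}^2 ,
\end{equation}
where the integral is over the points whose mollification ball lies in $V$. This follows by writing $F=G+(F-G)$.

Section \ref{sec:slack} contains a criterion for slackness. Theorems \ref{thm:3}, \ref{thm:1} and \ref{thm:2} are proved in Sections \ref{sec:3}, \ref{sec:1} and \ref{sec:2}, in this order.

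\section{Creating slack from curvature}\label{sec:slack}

We use the following \emph{symmetries}. The slack is unchanged by adding constants to $z$, by adding an infinitesimal rotation to $w$, and by the \emph{tilts}
\[
(w,v)\mapsto\big(w-vk-\tfrac12(k\cdot\xi)k,\ v+k\cdot\xi\big),\qquad k\in\R^2 .
\]
It transforms as a quadratic form under $z\mapsto(A^Tw(A\xi),v(A\xi))$. It is multiplied by $c^2$ under $z\mapsto(c^2w,cv)$.

For $v\in C^{1,1}$ put $z\oplus(\psi,\omega)=(w-\psi Dv+\omega,\ v+\psi)$. Then
\begin{equation}\label{eq:pert}
\cS\big(z\oplus(\psi,\omega)\big)=\cS z+2\psi D^2v-D\psi\otimes D\psi-2\sym D\omega .
\end{equation}
If $z^\pm$ are exact, $z^+-z^-=(\delta w,\delta v)$ and $0\le\chi\le1$, then $z=z^-+\chi(z^+-z^-)$ satisfies
\begin{equation}\label{eq:glue}
|\cS z|\le C\big(|D\delta v|^2+|D\chi|\,|\delta w+\delta v\,Dv^-|+|D\chi|^2\delta v^2\big).
\end{equation}
Finally, the second derivatives of $w$ are linear combinations of the first derivatives of $\sym Dw$. Hence
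\begin{equation}\label{eq:d2w}
|D^2w|\le C\big(|D\cS z|+|Dv|\,|D^2v|\big).
\end{equation}

The next lemma says that slack in one direction suffices, if the map is curved in the other.

\begin{lemma}\label{lem:slack}
For every $\Lambda\ge4$ there are $\eta>0$ and $\Lambda'$ with the following property. Let $(d,a)$ be a $\Lambda$-scale, and let $|D^2v|\le\Lambda a/d$ and $|\cS z|\le\Lambda a^2$ on $U$. For each $\xi\in U$ put $r=d(\xi)/\Lambda$. Assume that either $\cS z\ge\Lambda^{-1}a^2\id$ on $B(\xi,r)$, or there are orthonormal vectors $n,\tau$ such that
\begin{itemize}
\item[(i)] $\cS z\ge a^2(\Lambda^{-1}n\otimes n-\eta\,\id)$ on $B(\xi,r)$;
\item[(ii)] on some ball $B(\xi+t\tau,r/\Lambda)$ with $|t|\le r/2$, the function $\partial_\tau^2v$ has one sign and modulus at least $a/(\Lambda d)$.
\end{itemize}
Then there is a map $z'$, $\Lambda'$-slack on $U$ with the same scale, such that $z'-z$ is single-valued and vanishes outside $U$, and $|D(v'-v)|\le\Lambda'a$. The Lipschitz constant of $z'$ is bounded in terms of $\Lambda$, $\sup a$ and that of $z$.
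\end{lemma}

\begin{proof}
Choose points $\xi_j$ such that the balls $B_j'=B(\xi_j,r_j/(4\Lambda))$ cover $U$, and the balls $B_j=B(\xi_j,r_j)$ overlap at most $C(\Lambda)$ times. If the first alternative holds at $\xi_j$, put $\psi_j=0$ and $\omega_j=0$.

Otherwise use coordinates $(X_1,X_2)$ along $(n,\tau)$, centered at $\xi_j$, in units of $r_j/\Lambda$. The ball in (ii) is then the unit ball about a point $(0,t')$. Let $\beta\ge0$ be smooth, supported in $(-\frac12,\frac12)$, and equal to $1$ on $[-\frac14,\frac14]$. Let $\zeta$ be smooth and supported in $|X_2|<\Lambda/2+1$. We choose it so that, outside the interval $|X_2-t'|<\frac14$, we have $\zeta'\le0$ everywhere and $\zeta'\le-1$ for $|X_2|\le\frac14$. With $a_j=a(\xi_j)$ put
\[
\omega_j=a_j^2r_j\,\beta(X_1)\zeta(X_2)\,\tau,\qquad\psi_j=\pm C_1a_jr_j\,\beta(X_1)\beta(X_2-t'),
\]
where the sign is that in (ii). Let $L_j=2\psi_jD^2v-2\sym D\omega_j$. For large $C_1$, we have $L_j(\tau,\tau)\ge0$ everywhere and $L_j(\tau,\tau)\ge ca^2$ on $B_j'$. Also $|L_j|+|D\psi_j|^2\le Ca^2$. By Young's inequality, for fixed $c_1>0$ and small $\e$,
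\[
c_1a^2n\otimes n+\e L_j\ge\tfrac12c_1a^2n\otimes n+\e L_j(\tau,\tau)\,\tau\otimes\tau-C\e^2a^2\id .
\]
Let $\tilde z=z\oplus\e\sum_j(\psi_j,\omega_j)$. At each point, divide $\cS z$ equally among the balls $B_j$ containing it. Then \eqref{eq:pert} gives $\cS\tilde z\ge(c\e-C\e^2-C\eta)a^2\id$. We fix $\e$ and then $\eta$ so that the bracket is positive.

It remains to smooth $\tilde z$. Let $\tilde d\simeq d$ be smooth on $U$, with $|D^k\tilde d|\le Cd^{1-k}$ for $k=1,2$. With a radial mollifier $\varphi$, set
\[
z'(\xi)=\int\tilde z\big(\xi+\delta\tilde d(\xi)y\big)\varphi(y)\,dy .
\]
This operation commutes with tilts and with the addition of rigid motions. When estimating at $\xi$, we may thus assume that $|D\tilde v|\le Ca$ on the ball of integration. By Korn's inequality we may also assume that the mean of $|D\tilde w|^2$ over it is at most $Ca^4$. Then $Dw'$ and $Dv'$ differ from the averages of $D\tilde w$ and $D\tilde v$ by $O(\delta a^2)$ and $O(\delta a)$. By Jensen's inequality, $\cS z'$ is at least the average of $\cS\tilde z$ minus $C\delta a^2\id$. Moreover $|D^2w'|\le Ca^2/(\delta d)$ and $|D^2v'|\le Ca/(\delta d)$. Fixing $\delta$ small completes the proof.
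\end{proof}

In our applications $v$ is $C^{1,1}$ across $\partial U$, the ratio $a/d$ is bounded, and $z$ is exact just outside $U$. Then $Dv'$ and $\cS z'$ are Lipschitz across $\partial U$, and by \eqref{eq:d2w} so is $Dw'$.

\section{Proof of Theorem \ref{thm:3}}\label{sec:3}

We replace a slack map by an exact piecewise affine one, and then round off its edges. The rounding leaves slack regions with much smaller $J_h$, so the procedure can be iterated.

\subsection{An exact piecewise affine map}
Let $z$ be $\Lambda$-slack, and let $\lambda$ be large. We give $U$ the metric
\[
G=\frac{\lambda^2\,\cS z}{d^2\tr\cS z}.
\]
Given a point of $U$, use the symmetries to move it to $0$ and to arrange that
\[
G(0)=\cS z(0)=\id,\qquad z(0)=0,\qquad Dv(0)=0,\qquad Dw(0)=-\tfrac12\id .
\]
We call these \emph{normalized coordinates} at the point. On balls of bounded radius, $G$ then differs from $\id$ by $O(1/\lambda)$. By \eqref{eq:d2w}, $z$ differs from $(-\xi/2,0)$ by $O(1/\lambda)$ in $C^{1,1}$.

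\begin{lemma}\label{lem:ori}
If $\lambda$ is large in terms of $\Lambda$, there are a locally finite triangulation of $U$ and a continuous map $z^*$ that is affine and exact on each triangle. In normalized coordinates at any vertex, the following holds on its star, with an absolute constant $C$.
\begin{itemize}
\item[(a)] The edge lengths lie in $[1/C,C]$, the angles are at least $1/C$, and $|z^*|+|Dz^*|\le C$.
\item[(b)] $Dv^*$ jumps by at least $1/C$ across every edge.
\item[(c)] For some sign and some $k$ with $|k|\le C$, we have $\pm(v^*(\xi)-v^*(0)-k\cdot\xi)\ge|\xi|/C$.
\end{itemize}
\end{lemma}

\begin{proof}
{\bf Step 1.} A net.
Take a maximal $1$-separated set for $G$, and move its points one after another by at most $1/10$. We put each point at distance at least $\tau_0$ from all circles through three points that were placed before it and lie within distance $10$. Circles and distances refer to the metric frozen at the point. The number of these circles is bounded, so an absolute $\tau_0>0$ will do.

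The resulting net is $\frac7{10}$-separated, and its empty circles have radius at most $\frac65$. Hence Delaunay triangles are uniformly nondegenerate. No fourth point lies within $c\tau_0$ of a Delaunay circle, since otherwise the last of the four points to be placed would be too close to the circle through the others. For large $\lambda$, the Delaunay triangulations for the metrics frozen at nearby points therefore agree locally. They fit together to a triangulation of $U$, whose dual Voronoi edges have length at least $c$.

To a Delaunay edge $pp'$ with dual edge $oo'$ we associate the kite $pop'o'$. These kites tile the domain.

{\bf Step 2.} The model $z=(-\xi/2,0)$.
On $\R^5$ consider the quadratic form $q(\xi,w,v)=-2\xi\cdot w-v^2$. An affine map on a triangle is exact if and only if $q$ vanishes on the three edges of its graph. In the variables $\tilde w=w+\xi/2$ and $u=\xi-\tilde w$ we have $q=|u|^2-|\tilde w|^2-v^2$. We write points as $(u,\tilde w,v)$.

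Lift each point $p$ of the net to $P=(p,0,0)$. Lift each Voronoi vertex $o$, with circumradius $R_o$, to $O=(o,0,R_o)$. Then $q(O-P)=0$ along the sides of the kites. The diagonals satisfy
\begin{equation}\label{eq:diag}
q(P-P')>0,\qquad q(O-O')=|o-o'|^2-(R_o-R_{o'})^2>0 .
\end{equation}

Let $u$ be the point where the bisector of the kite's angle at $p$ meets $oo'$. It has the same distance $r>0$ from the four lines containing the sides. Let $v>0$ be the distance from $p$ to the foot of the perpendicular from $u$ on the line $po$. By Pythagoras, every point $M=(u,\tilde w,v)$ with $|\tilde w|=r$ satisfies
\begin{equation}\label{eq:M}
q(M-P)=q(M-P')=q(M-O)=q(M-O')=0 .
\end{equation}
The positions $\xi=u+\tilde w$ of these points form the circle inscribed in the four lines. Joining such a position to the corners divides the kite into four triangles, unless it is one of the points of tangency. The affine interpolation is exact on each of them.

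We record three facts.
\begin{itemize}
\item $Dv$ jumps across the four inner edges. Otherwise three corners would lie in one null plane, against \eqref{eq:diag}.
\item Different points $M,M'$ give different values of $Dv$ on the triangle at any given side. Otherwise the two exact affine maps would coincide, whereas $q(M-M')<0$.
\item If $p''$ is the third vertex of the Delaunay triangle with center $o$, then
\begin{equation}\label{eq:third}
q(M-P'')=|u-p''|^2-|u-p|^2>0 ,
\end{equation}
because $u$ is interior to the Voronoi edge.
\end{itemize}
The model configurations form a compact family, so all these statements hold uniformly.

{\bf Step 3.} Perturbation.
For the actual map, lift the net to the graph of $z$. For each Delaunay triangle, fix $o$ as its circumcenter in one of the frozen metrics. Solve the three equations $q(O-P)=0$ for the values $(w,v)$ of $O$. In the model their Jacobian has rows $-2(o-p,R_o)$ and is invertible. So there is a solution $O(1/\lambda)$-close to the model.

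In the model the corners $P,P',O,O'$ are affinely independent and lie in $\{\tilde w=0\}$, while $M$ does not. Hence the four equations \eqref{eq:M} have independent gradients, and their solution curve persists too. On this curve select five uniformly separated candidates, away from the points of tangency. Now go through the kites in turn. Each of the four neighbors of a kite rules out at most one candidate, if we require a jump of $Dv$ of size at least $c$ across the common side. Choosing a remaining candidate gives $z^*$ with (a) and (b).

{\bf Step 4.} Property (c).
At a vertex $P$ all neighbors have $v\ge c$, so (c) holds. Consider a vertex $M$ or $O$, which has degree $4$ or $6$. Let $E_i\in\R^5$ be its edge vectors, and extend the star to an exact cone on the plane. Integrating the identity $\cS z^*=0$ along a segment and using Jensen's inequality gives $q(E_i-E_j)\ge0$. Equality holds only if $v^*$ is affine on the segment between the two endpoints. By (b), the two edges are then adjacent, or they form a straight line.

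Suppose that no $k$ gives a strict sign in (c). By separation, some convex combination $\sum t_iE_i$ has vanishing $\xi$- and $v$-components. Then
\[
\sum_{i,j}t_it_j\,q(E_i-E_j)=-2q\Big(\sum_it_iE_i\Big)=0 .
\]
Two adjacent edges cannot combine to zero, so two of the edges form a straight null line. Each side of this line must contain at least two more edges, since a single one would carry no jump. This is impossible at $M$. At $O$ it leaves only the pairs excluded by \eqref{eq:third}. The same argument applies to limits of stars, so (c) is uniform by compactness.
\end{proof}

\subsection{Pushing in the vertices}
We round each edge by a thin cylinder, which turns into a thin cone near each end. Property (c) lets us push the tip of each star inwards. This creates slack along a loop around the vertex. Inside the triangles a straight pleat absorbs it exactly, and at the edges it is used to join the cone to the cylinder.

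\begin{lemma}\label{lem:push}
There is an absolute $\Lambda_0$ with the following property. Let $z^*$ be as in Lemma \ref{lem:ori}, let $s$ be small, and let $\mu$ be large in terms of $s$. Then there are a map $z'$ and disjoint open \emph{tiles}, one for each end of each edge, such that $z'$ is exact on $U$ outside the tiles. In normalized coordinates at each vertex, the following holds on its star.
\begin{itemize}
\item[(a)] Each tile at this vertex has area at most $Cs/\mu^2$. On it $z'$ is $\Lambda_0$-slack, with $d'$ the distance to its complement and $a'=\mu d'\le Cs$.
\item[(b)] $|z'|+|Dz'|\le C(s,\mu)$, and $|D^2z'|\le C(s,\mu)/\dist(\cdot,\mathcal V)$ away from the set $\mathcal V$ of vertices.
\end{itemize}
\end{lemma}

\begin{proof}
{\bf Step 1.} Rounding the edges.
Fix even functions $\gamma_\pm\in C^{1,1}(\R)$ with $\gamma_\pm(y)=\pm|y|/2$ for $|y|\ge1$, as follows. The derivative $\gamma_\pm'$ is affine on $[0,\frac12]$ and on $[\frac12,1]$, and $\gamma_\pm'(\frac12)=-c_\pm$. Here $c_\pm>\frac12$ solves $2c_\pm^2\mp c_\pm/2=5/4$, so that $\int_0^1\gamma_\pm'^2=\frac14$. Note that $\gamma_\pm''<0$ for $|y|<\frac12$, and $\gamma_\pm''>0$ for $\frac12<|y|<1$.

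After applying symmetries, an edge lies on the $\xi_1$-axis, and near it
\[
w^*=(0,-\vartheta^2\xi_2/8),\qquad v^*=\pm\vartheta|\xi_2|/2,\qquad\vartheta\simeq1 .
\]
Put $g(y)=\vartheta\mu^{-1}\gamma_\pm(\mu y)$ and $W(y)=-\frac12\int_0^yg'^2$. The \emph{cylinder} is given by $w=(0,W(\xi_2))$ and $v=g(\xi_2)$. We fix one cylinder for each edge. For $r\simeq1$, the \emph{cone} with apex at the endpoint $0$ is
\[
w=\frac{\xi_1}r\Big(-\frac{g(y)^2/2+yW(y)}r,\ W(y)\Big),\qquad v=\frac{\xi_1}r\,g(y),\qquad y=\frac{r\xi_2}{\xi_1}.
\]
Differentiation shows that both are exact. They equal $z^*$ for $|\xi_2|\ge1/\mu$ and for $|y|\ge1/\mu$, respectively. Where $|\xi_1-r|\le C/\mu$, they differ by $O(\mu^{-2})$ and their gradients differ by $O(\mu^{-1})$.

Now fix a vertex. After a tilt, and after replacing $v$ by $-v$ if necessary, we have $v^*(0)=0$ and $v^*\ge|\xi|/C$ on its star. The curvature of the rounded strips has the same sign along all their borders. We assume it is positive; otherwise the functions $f$ and $\psi$ below change sign.

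Fix a small absolute $t_0>0$, so that the sets $\{v^*\le2t_0\}$ of different vertices are disjoint. On each edge, choose $r$ as the point where $v^*=t_0$. Put $\ell=s/\mu$. Use the cones below the level $t_0-\ell/4$ and the cylinders above the level $t_0+\ell/4$, and join them with a cutoff. Call the result $z_0$, and set
\[
X_1=(v_0-t_0)/\ell .
\]
By \eqref{eq:glue}, $\cS z_0=O(1/(s\mu))$. It is supported in the strips, within $\{|X_1|<\frac13\}$. The level curves of $v_0$ are uniformly transversal to the rulings of the strips.

{\bf Step 2.} The pleat.
Let $f_0\in C^{1,1}$ be supported in $[-1,1]$, with $f_0''=-1$ on $|X|<\frac12$ and $f_0''=1$ on $\frac12<|X|<1$. Put $f(t)=s\ell f_0((t-t_0)/\ell)$, and define $k=O(s)$ by $f'=k+k^2/2$. Set
\[
F(t)=\frac12\int_t^\infty k^2,\qquad F_0(t)=c_s\int_t^\infty f ,
\]
with $c_s$ chosen so that $F_0=F$ for $t\le t_0-\ell$. We evaluate these functions at $t=v_0$. Given a function $\sigma$ with values in $[0,1]$, let
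\[
H=\sigma F+(1-\sigma)F_0,\qquad z_1=z_0\oplus(\sigma f+H,\ H\,Dv_0).
\]
Where $|X_1|\ge1$, this only adds a constant to $v_0$, and the constant is zero for $X_1\ge1$. By \eqref{eq:pert},
\begin{equation}\label{eq:z1}
\cS z_1=\cS z_0+2\sigma fD^2v_0-D(\sigma f+H)\otimes D(\sigma f+H)-2\sym(Dv_0\otimes DH).
\end{equation}
We take $\sigma=1$ outside the strips. There $z_0$ is affine, $(f+F)'=k$ and $F'=-k^2/2$, so $z_1$ is exact. In the main part of each strip we take $\sigma=0$. There
\begin{equation}\label{eq:main}
\cS z_1=\cS z_0+(2c_sf-c_s^2f^2)\,Dv_0\otimes Dv_0,\qquad c_sf\simeq s^2f_0(X_1).
\end{equation}

{\bf Step 3.} The borders of a strip.
Near a border, let $\ell X_2$ be the signed distance from it, positive inside the strip. We use the border of the cone for $X_1\le-\frac13$ and that of the cylinder for $X_1\ge\frac13$, and interpolate in between. Let $\sigma=1$ for $X_2\le4$. For $X_2\ge4$ let $\sigma=\cos^2(\e_1(X_2-4))$ until it reaches $0$. Here $\e_1$ is a small absolute constant, and $\sigma'^2=4\e_1^2\sigma(1-\sigma)$.

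Below, $o(1)$ refers to letting $\mu\to\infty$ and then $s\to0$. On the scale $\ell$, the coordinates $(X_1,X_2)$ become affine in this limit. In these coordinates, $D^2v_0/(s\ell)=\kappa\,e_2\otimes e_2+o(1)$ for $X_2>0$, with a constant $\kappa\simeq1$. For $X_2<0$ the map $z_0$ is affine. The only exception is a sliver $|X_2|=o(1)$, $|X_1|<\frac13$, in which $\kappa$ is replaced by a function with values in $[0,\kappa]$.

By \eqref{eq:z1}, for $X_2>0$ we have $(s\ell)^{-2}\cS z_1=S+o(1)f_0$, where
\[
S_{11}=\sigma(1-\sigma)f_0'^2+c_1(1-\sigma)f_0,\qquad|S_{12}|\le C|\sigma'|f_0^{3/2},\qquad S_{22}=2\kappa\sigma f_0-\sigma'^2f_0^2
\]
and $c_1=\int f_0'^2/\int f_0$. For small $\e_1$ this gives
\begin{equation}\label{eq:fade}
S\ge cf_0\big((1-\sigma)\,e_1\otimes e_1+\sigma\,e_2\otimes e_2\big).
\end{equation}

We now extend the slack into a cap below the border. Let $m:[-1,1]\to[0,1]$ be smooth, positive inside, constant on $[-\frac34,\frac34]$, and equal to $1-|X_1|$ near $\pm1$. Thus $m^2\simeq f_0$. Put $\rho=(X_2+m(X_1))_+$. Near the border, the tile is $\{|X_1|<1,\ \rho>0\}$, so that $d'\simeq\ell\min(\rho,m)$.

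Let $\beta$ be a smooth cutoff equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $\chi(X_1)$ be a smooth cutoff equal to $1$ for $|X_1|\ge\frac34$ and to $0$ for $|X_1|\le\frac23$. On $|X_1|<1$ define
\[
\omega=-\e_2\rho^3\beta(X_2/m),\qquad\psi=\e_2C_2\big(\rho\,\beta(X_2/2m)\,\chi\big)^2 ,
\]
extend both by zero, and set $z_2=z_1\oplus(s\ell\psi,\ (s\ell)^2\omega\,DX_2)$. On their supports $\sigma=1$, and on the support of $\psi$ we have $f_0''=1$. By \eqref{eq:pert}, the limiting slack changes by
\[
2\psi\,(e_1\otimes e_1+\kappa1_{\{X_2>0\}}e_2\otimes e_2)-D\psi\otimes D\psi-2\sym(e_2\otimes D\omega).
\]
We examine the last two terms.
\begin{itemize}
\item The $22$-entry of the last term is $6\e_2\rho^2$ for $X_2\le m$. For $X_2>m$ it is $O(\e_2m^2)$, which is absorbed by \eqref{eq:fade}.
\item Its $12$-entry is $O(\e_2\rho^2)$, and it vanishes except where $\psi=\e_2C_2\rho^2$.
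\item $|D\psi|^2\le C\e_2C_2\psi$.
\end{itemize}
Fix $C_2$ large and then $\e_2$ small. In the part of the tile where $\sigma=1$, including the sliver, the limiting slack of $z_2$ is then at least $c\min(\rho,m)^2\,e_2\otimes e_2$. All errors are $o(1)\min(\rho,m)^2$.

{\bf Step 4.} Conclusion.
The tile is the part of $\{|X_1|<1\}$ in the strip, together with the two caps. It has length $O(1/\mu)$ and width $O(\ell)$. On it, $|D^2v_2|\le C\mu$ and $|\cS z_2|\le Ca'^2$. We check the hypotheses of Lemma \ref{lem:slack}.

Where $\sigma\ge\frac12$, take $n$ parallel to $DX_2$. Then (i) follows from Step 3. The limiting curvature along $\tau$ is $\sigma f_0''+O(\e_2C_2)$, which gives (ii).

Where $\sigma\le\frac12$, take $n$ parallel to $Dv_0$ at the center of the ball. The direction of $Dv_0$ varies by $O(s)$ on the ball, so (i) follows from \eqref{eq:main} and \eqref{eq:fade}. The curvature along $\tau$ is that of the strip, up to a small relative error, which gives (ii).

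In both cases the curvature changes sign only across well separated curves transversal to $\tau$. So the hypotheses hold with an absolute $\Lambda$, and with an error $o(1)$ in place of $\eta$. Apply Lemma \ref{lem:slack} on each tile. This proves (a). Claim (b) follows from the formulas above and \eqref{eq:d2w}.
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Given $\e>0$, apply Lemmas \ref{lem:ori} and \ref{lem:push}, and put $z'=z$ outside $U$. We undo the normalization. The unit of length is comparable to $d$ and the unit of slope to $a$, with constants depending on $\Lambda$. Each ball $B(\xi,d(\xi)/2)$ contains at most $C(\Lambda)$ vertices.

On each tile $U_j$, the map $z'$ is $\Lambda_0$-slack for a constant metric. We scale this metric so that it is within a factor $K(\Lambda)$ of the given one. By Lemma \ref{lem:push}(a), $\int_{U_j}(a'/d')^2\le C(\Lambda)sa^2$. Also $d'\le d$. For small $s$ we therefore have
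\begin{equation}\label{eq:contr}
a'\le\e a,\qquad\sum_{U_j\cap V\ne\emptyset}J_h(U_j)\le\e J_h(V^*),
\end{equation}
where each term on the left is computed with the scale and the metric of its tile.

Let $F=D(z'-z)$ and $\delta=\min(d,\dist(\cdot,\mathcal V))$. By Lemma \ref{lem:push}(b), with $C=C(\Lambda,\e)$,
\[
|D(v'-v)|\le Ca,\qquad|F|\le C(1+L_0)a,\qquad|DF|\le C(1+L_0)a/\delta .
\]
Moreover $|z'-z|\le C(1+L_0)ad$, so $z'-z$ is Lipschitz across $\partial U$. Taking $G=F\min(1,\delta/h)$ in the definition of $[F]_{h,V}$ gives
\begin{equation}\label{eq:incr}
[F]_{h,V}^2\le C(1+L_0)^2\int_{V\cap U}\frac{a^2}{\max(\delta,h)^2}\le C(1+L_0)^2J_h(V^*).
\end{equation}
The logarithm in $J_h$ comes from the integral near the vertices. Note that $G$ vanishes outside $U$, so these estimates can be added over disjoint sets $U$.

Now repeat the step on each tile, in its own metric, and continue. This yields maps $z^{(1)}=z',z^{(2)},\dots$. From the second step on we have $\Lambda=\Lambda_0$, so the constants no longer change. The metrics of the tiles of $z^{(k)}$ are within a factor $K_k=K(\Lambda)K(\Lambda_0)^{k-1}$ of the original metric. Passing to the original metric costs a factor $K_k^{c}$, with $c$ absolute. Since $K(\Lambda_0)$ does not depend on $\e$, we may fix $\e$ with $\e K(\Lambda_0)^{c'}\le\frac14$, for a large absolute $c'$.

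By \eqref{eq:contr}, the increments of $Dv^{(k)}$ are summable in $L^\infty$, so $Dv^{(k)}$ stays bounded. Then \eqref{eq:contr} and \eqref{eq:incr} give
\[
\|D(z^{(k+1)}-z^{(k)})\|_{L^\infty}\le C2^{-k},\qquad[D(z^{(k+1)}-z^{(k)})]_{h,V}^2\le C4^{-k}J_h(V^*).
\]
Also $\cS z^{(k)}\to0$ uniformly on $U$. The limit $\hat z$ is exact on $U$, and the estimates follow from the triangle inequality.
\end{proof}

\section{Three-dimensional elasticity -- Proof of Theorem \ref{thm:1}}\label{sec:1}

By scaling we may assume $b=1$. Let $\Sigma_\beta$ be obtained from the plane by removing the half-strip $\{\xi_1\le0,\ |\xi_2|<\beta/2\}$ and gluing its two long sides by a translation. Its boundary is a loop of length $\beta$. The dislocated sheet will be a subset of $\Sigma_1$, but we first work on $\Sigma=\Sigma_{1/2}$.

A \emph{profile} is an odd Lipschitz function $p$ of $\xi_2$. It defines the exact cylinder $Z[p]$, with $w=(0,-\frac12\int_0^{\xi_2}p^2)$ and $v=g(\xi_2)$, where $g'=p$. Our initial profile $p_0$ will satisfy
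\begin{equation}\label{eq:p0}
p_0(\tfrac14)=0,\qquad\int_{-1/4}^{1/4}p_0^2=2 .
\end{equation}
Then $Z[p_0]$ defines a $C^{1,1}$ map on $\Sigma$ with multivalued $w$. Across the removed strip, $\xi_2$ jumps by $\frac12$ and $w_2$ by $-1$.

\subsection{Wearing down a wrinkle}

\begin{proposition}\label{prop:needle}
There are absolute constants $\Lambda',A,C$ with the following property. For every small $s>0$ there are a profile $p_0$ satisfying \eqref{eq:p0} and a map $z$ on $\Sigma$, which is $\Lambda'$-slack on a set $U$ and exact outside it. The difference $z-Z[p_0]$ is single-valued and vanishes near $\partial\Sigma$. For all $h>0$,
\[
|Dz|+a\le C,\qquad\int_\Sigma|D^2z|^2\le s^{-A},\qquad J_h(U)\le Cs\log(2+1/h).
\]
\end{proposition}

\begin{proof}
We use a small absolute constant $\e$, fixed in Step 5, and take $s$ small in terms of $\e$. Until then, constants do not depend on $\e$ or $s$.

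{\bf Step 1.} Profiles.
Let $c_0=8\sqrt{12}$. On $y\ge0$, each profile consists of a finger followed by a tail. A \emph{finger} of height $H\in[4s,\sqrt{12}]$ rises from $p(0)=0$ to $H$, and returns symmetrically to $0$ at a point $y_*$. A \emph{plain} finger has $|p'|=c_0$. A \emph{sharp} finger has, at distance $r$ from its top,
\[
|p'|=\max\big\{c_0,\ \min\{(\e/s)^3,\ s^3(\e r)^{-3/2}\}\big\}.
\]
On either side of the top, $p$ drops by at most $3s$ within the region where $|p'|>c_0$.

The tail is modeled on the function
\[
T(y)=-c_0y\quad(0\le y\le s),\qquad T(y)=-c_0s\,(y/s)^{-1/4}\quad(y\ge s).
\]
The profile $p_0$ is the plain finger of height $\sqrt{12}$, followed by $T(y-\frac14)$. It satisfies \eqref{eq:p0}.

Let $Y_0=s^{-6}$. We continue any other finger, for $y\ge y_*$, by
\[
p(y)=T\big(y-y_*-(\tfrac14-y_*)\chi(y/Y_0)-\beta Y_0\varphi(y/Y_0)\big).
\]
Here $\chi$ increases smoothly from $0$ to $1$ on $[1,2]$, and $\varphi\ge0$ is a fixed bump in $(1,2)$. Thus $p=p_0$ for $y\ge2Y_0$. We choose $\beta$ so that
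\begin{equation}\label{eq:len}
\int_0^{2Y_0}p^2=\int_0^{2Y_0}p_0^2 .
\end{equation}
At $\beta=0$ the two sides differ by $O(1)$. The derivative of the left side in $\beta$ has size $Y_0T(Y_0)^2\simeq s^{-1/2}$. So there is a solution $\beta=O(s^{1/2})$, and $|p'(y)|\simeq(1+(y-y_*)/s)^{-5/4}$ on the tail. We normalize all primitives $g$ to agree for $|y|\ge2Y_0$.

A sharp finger can be lowered as follows. Let $\ell_0=s^4/\e^2$, and let $Y$ be the signed distance from the top in units of $\ell_0$. For $|Y|\le1$ we have $p=H-\e s|Y|$. Replace $|Y|$ by
\[
\Pi(Y)=|Y|+\e\varphi_0(Y)+\alpha_1\varphi_1(Y)+\alpha_2\varphi_2(Y).
\]
The $\varphi_i\ge0$ are even smooth bumps in $(-1,1)$, with $\varphi_0(0)=1$. The supports of $\varphi_1$ and $\varphi_2$ lie in disjoint intervals of positive values of $|Y|$. By the implicit function theorem, there are $\alpha_i=O(\e)$ with $\int\Pi=\int|Y|$ and $\int\Pi^2=\int Y^2$.

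The \emph{lowered} profile has height $H-\e^2s$. Its cylinder agrees with the original one outside $|Y|\le1$. Inside, the difference satisfies
\begin{equation}\label{eq:low}
|D\delta v|\le C\e(\e s),\qquad|\delta v|\le C\e(\e s)\ell_0,\qquad|\delta w+\delta v\,Dv|\le C\e(\e s)^2\ell_0 .
\end{equation}
For the last bound, integrate by parts: $\delta w_2+p\,\delta v=\int(p'\delta v-\frac12(\delta p)^2)$.

Now define profiles $p_k^\pm$ for $k=1,\dots,K$, as follows.
\begin{itemize}
\item $p_1^\pm=p_0$.
\item For $1<k<K$, $p_k^-$ is sharp and has the height of $p_{k-1}^+$, and $p_k^+$ is its lowered version.
\item $p_K^-=p_K^+$ is plain and has the height of $p_{K-1}^+$.
\end{itemize}
We stop when the height lies in $[4s,5s]$. Hence $K\le C/(\e^2s)$.

{\bf Step 2.} Exact pieces.
Let $L=s^{-A_0}$, with $A_0$ a large absolute constant. Use $Z[p_0]$ for $\xi_1<L$ and $Z[p_K^+]$ for $\xi_1>KL$.

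On $y\ge0$, the profiles $p_k^+$ and $p_{k+1}^-$ both have three monotone branches, with the same ranges. So there is an odd increasing map $\phi$ with $p_{k+1}^-\circ\phi=p_k^+$. It is the identity for $|y|\ge2Y_0$, and it is bi-Lipschitz with constant at most $s^{-C}$. Let $v$ be affine on each segment from $(kL,y)$ to $((k+1)L,\phi(y))$, with end values $g_k^+(y)$ and $g_{k+1}^-(\phi(y))$. On such a segment,
\[
\partial_2v=p_k^+(y),\qquad L\,\partial_1v=g_{k+1}^-(\phi(y))-g_k^+(y)-p_k^+(y)(\phi(y)-y).
\]
Thus $v\in C^{1,1}$ and $\det D^2v=0$. Hence $Dv\otimes Dv$ is a symmetric gradient, and there is $w$ such that $(w,v)$ is exact. We may take $w_1$ even and $w_2$ odd in $\xi_2$, so that $w_2=-\frac12\int_0^{\xi_2}(\partial_2v)^2$. By \eqref{eq:len} and this symmetry, the piece equals $Z[p_0]$ for $|\xi_2|\ge2Y_0$, once a constant is subtracted from $w_1$.

For large $A_0$, the segments can be prolonged by $Y_0$ at both ends without crossing. Within distance $Y_0$ of either end, the piece differs from the cylinder of the end profile by at most $s^{-C}/L$ in $C^1$. For $v$ and $w_2$ this follows from the formulas. For $w_1$ it follows from $\partial_2w_1=-\partial_1w_2-\partial_1v\,\partial_2v$ and $\partial_1w_1=-\frac12(\partial_1v)^2$.

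{\bf Step 3.} Joining the pieces.
Choose smooth even functions $\ell_k(\xi_2)$ with
\[
\ell_k\simeq s^2|(p_k^-)'|^{-2/3},\qquad|\ell_k'|\le C\e,\qquad|\ell_k''|\le C/\ell_k .
\]
This is possible because $s^2|p'|^{-2/3}$ equals $\max(\ell_0,\e r)$ near a sharp top, is comparable to $s^2$ on the rest of the finger, and is comparable to $s^2(1+(y-y_*)/s)^{5/6}$ on the tail. Put
\[
d_k=(\ell_k-|\xi_1-kL|)_+,\qquad\kappa_k=s^3\ell_k^{-3/2}\simeq|(p_k^-)'| .
\]
Join adjacent pieces by a cutoff in $X=(\xi_1-kL)/\ell_k$, with transition in $|X|<\frac13$. This has an effect only for $|\xi_2|\le2Y_0$. Near a sharp top we have $\kappa_k\ell_k\simeq\e s$. By \eqref{eq:glue}, \eqref{eq:low} and Step 2, the slack created by the joining is at most $C\e\kappa_k^2d_k^2$, if $A_0$ is large. Up to small relative errors, $D^2v$ is a convex combination of the Hessians on the two sides.

Let $\Theta(X)=\int_{-\infty}^X(1-t^2)_+^2\,dt$. We will add the field $\omega_k=-s^6\Theta(X)e_1$ to $w$. Since $s^6\Theta'/\ell_k\simeq\kappa_k^2d_k^2$, it satisfies
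\begin{equation}\label{eq:gap}
|D\omega_k|\le C\kappa_k^2d_k^2,\qquad-2\sym D\omega_k\ge\kappa_k^2d_k^2\,(c\,e_1\otimes e_1-C\e^2\id).
\end{equation}

{\bf Step 4.} The far field.
Near the right end use the coordinates $X=(\xi_1-(K+1)L)/s$ and $Y=\xi_2/s$. Measure $v$ in units of $s^2$ and $w$ in units of $s^3$. The final profile then has $|p|\le C(1+|Y|)^{-1/4}$ and $|p'|\simeq(1+|Y|)^{-5/4}$. Put
\[
N=\sqrt{1+Y^2+X^2/4},\qquad\rho=X+N,\qquad\Psi=\rho_+^4\,(4\rho-X)^{-5/2}.
\]
On $\{\rho>0\}$ we have $4\rho-X=3\rho+N\simeq N$ and $\partial_X\rho\ge\frac12$. We claim that there
\begin{equation}\label{eq:psi}
c\big(\rho^2N^{-5/2}D\rho\otimes D\rho+\rho^4N^{-9/2}\id\big)\le D^2\Psi\le C\rho^2N^{-5/2}\id .
\end{equation}
Indeed, the Hessian of $(\rho,t)\mapsto\rho^4t^{-5/2}$ is comparable to its diagonal part, since $12\cdot\frac{35}4>10^2$. The remaining term of $D^2\Psi$ is $\rho^3(3\rho+N)^{-7/2}(2\rho+4N)D^2N\ge0$. The claim follows from these two facts and the identity $(\partial_Y\rho)^2+N\partial_Y^2N=1$.

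Let $\chi$ be a cutoff supported in $\{X\ge1,\ |Y|\le X\}$ and equal to $1$ on $\{X\ge2,\ |Y|\le X/2\}$, with $|D^j\chi|\le CN^{-j}$. Subtract from the cylinder its value on the axis, multiply by $1-\chi$, and add that value back. This creates slack of size $O(N^{-1/2})$, and only where $\rho\simeq N$. Afterwards $|D^2v|\le CN^{-5/4}$ on $\{\rho>0\}$. Now add $-C_*D\Psi$ to $w$. For a large absolute $C_*$, this error is absorbed by \eqref{eq:psi}. In the original units, put $d_+=s\rho_+$ and $\kappa_+=N^{-5/4}$.

Do the same at the left end, with $X=-(\xi_1+L)/s$ and with $sY$ the signed distance from the gluing line, continued as $\pm(|\xi_2|-\frac14)$. There the profile is $T$, extended as an odd function. This defines $d_-$ and $\kappa_-$. Both cutoffs are applied first. Then the two potentials and all the $\omega_k$ are added.

{\bf Step 5.} Slackness.
Let $d=c\max(d_+,d_-,d_1,\dots,d_K)$, with $c$ such that $d$ is $1$-Lipschitz. Let $\kappa$ be the weight belonging to an index that attains the maximum, and put $a=\kappa d$. If two of the functions $d_\pm,d_k$ are positive at a point, then $|\xi_2|\ge cL$, and their weights are both comparable to $(|\xi_2|/s)^{-5/4}$.

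Two of the sets $\{d_k>0\}$ meet only where $|\xi_2|\gg KL$. There $d\simeq|\xi_2|$ and $\ell_k\le Cs|\xi_2|$. So all the $\omega_k$ together contribute at most $CKs^2a^2$ to the slack, which is negligible. Altogether $(d,a)$ is a $\Lambda$-scale, and $|D^2v|\le\Lambda a/d$ and $|\cS z|\le\Lambda a^2$.

We check the remaining hypotheses of Lemma \ref{lem:slack}.
\begin{itemize}
\item If the maximum is attained by $d_k$, then (i) holds with $n=e_1$, by \eqref{eq:gap}.
\item If it is attained by $d_\pm$ and $\rho\ge cN$, the slack is positive definite, by \eqref{eq:psi}.
\item If it is attained by $d_\pm$ and $\rho<cN$, then (i) holds with $n$ parallel to $D\rho$. On the ball, $D\rho$ varies by $O(\rho/(\Lambda N))$, and this is absorbed by the second term in \eqref{eq:psi}.
\end{itemize}
In the first and third cases, $\tau$ is uniformly transversal to the rulings. The curvature across the rulings has modulus comparable to $\kappa$. It changes sign only at the tops of the fingers and at the minima of the tails, and these are at least $cd$ apart. This gives (ii).

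The constant $\Lambda$ is absolute, and the error in (i) is at most $C\e a^2$. We fix $\e$ so that $C\e\le\eta(\Lambda)$, and apply Lemma \ref{lem:slack}.

{\bf Step 6.} The cost.
For each $k$,
\[
\int_{\{d_k>0\}}\kappa_k^2\le Cs^2\int_\R\kappa_k^{4/3}\,d\xi_2\le Cs^2 .
\]
Here a sharp top contributes $O(\e)$ to the last integral, the rest of the finger $O(1)$, and the tail $O(s)$. Each far field contributes $s^2\int N^{-5/2}\,dX\,dY\le Cs^2$. These bounds persist with an extra factor $\log(2+d)$ in the integrals. Since $K\le C/s$, we obtain $J_h(U)\le Cs\log(2+1/h)$.

Outside $U$ we have $|\xi_1|\le CKL$ and $|\xi_2|\le CKL$, as well as $|D^2v|\le Cs^{-3}$. Inside $U$ we have $|D^2v|\le Ca/d$. With \eqref{eq:d2w} this gives $\int|D^2z|^2\le s^{-A}$. The bounds on $Dz$ and $a$ are clear from the construction.
\end{proof}

\subsection{From exact maps to isometries}

\begin{lemma}\label{lem:cay}
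Let $\hat z=(w,v)$ be exact on $\Sigma$, with $|D\hat z|\le C_0$. Let $\hat z-Z[p_0]$ be single-valued and vanish near $\partial\Sigma$. Then there is a Lipschitz map $y:\Sigma_1\to\R^3$ with $Dy^TDy=\id$ almost everywhere and $[Dy]_h\le C(C_0)[D\hat z]_h$.
\end{lemma}

\begin{proof}
Put $x=\xi-w/2$ and $y=(\xi+w/2,\ v)$. By \eqref{eq:p0}, $y$ is single-valued, while the branches of $x$ differ by multiples of $e_2$. The key identity is
\[
|dx|^2-|dy|^2=-2\,d\xi\cdot dw-dv^2=\cS\hat z(d\xi,d\xi)=0 .
\]
Since $\sym Dw\le0$, on discs we have $(x(\xi)-x(\xi'))\cdot(\xi-\xi')\ge|\xi-\xi'|^2$. Hence the branches of $x$ are uniformly bi-Lipschitz charts. They give $\Sigma$ a new complete flat structure, in which $y$ is isometric.

Near the boundary this structure is that of $\Sigma_1$. So the boundary is a segment of length $1$ whose ends meet at the interior angle $3\pi$. The universal cover is a $\mathrm{CAT}(0)$ space, and its boundary is a geodesic, hence convex \cite[Chapter II.4]{BH}. The rays that leave the boundary at angles at least $\pi/2$ therefore never return or meet again, and they fill the surface. They sweep out a half-strip of width $1$ and a sector of angle $2\pi$. Thus the surface is $\Sigma_1$.

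In the charts $x$, the gradient of $y$ is
\[
\begin{pmatrix}\id+Dw/2\\ Dv^T\end{pmatrix}(\id-Dw/2)^{-1}.
\]
This is a Lipschitz function of $D\hat z$ on the set where $\sym Dw\le0$ and $|D\hat z|\le C_0$. We extend it to a globally Lipschitz function. Composition with this function, and the bi-Lipschitz change of variables, increase $[\,\cdot\,]_h$ by at most a constant factor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Apply Theorem \ref{thm:3} to the map of Proposition \ref{prop:needle}, and then apply Lemma \ref{lem:cay}. We obtain an isometry $y$ of $\Sigma_1$ with
\[
[Dy]_h^2\le C\big(s^{-A}+s\log(2+1/h)\big).
\]
Let $y_h$ be its mollification at scale $h/20$, and set
\[
\tilde Y(x',x_3)=y_h(x')+x_3\,\partial_1y_h\wedge\partial_2y_h .
\]
The matrix $(Dy,\partial_1y\wedge\partial_2y)$ is a rotation almost everywhere. Hence, for $|x_3|<h/2$,
\[
\dist(D\tilde Y,SO(3))\le C\big(|Dy_h-Dy|+h|D^2y_h|\big).
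\]

The map $\Phi(x')=x'+\frac\theta{2\pi}e_2$, with $\theta\in(-\pi,\pi)$, preserves $x_1$. On $\{|x'|>1\}$ it is increasing along vertical lines, and it opens the negative $x_1$-axis to the half-strip of width $1$. So it embeds $\{|x'|>1\}$ in $\Sigma_1$, at distance at least $1/10$ from the boundary. The gradient of $(\Phi(x'),x_3)$ is $P$. With $Y(x',x_3)=\tilde Y(\Phi(x'),x_3)$, estimate \eqref{eq:mol} gives
\[
E_{1,h,R}(Y)\le Ch^2\big(s^{-A}+s\log(2+1/h)\big)
\]
for every $R$. Choose $s=c(\log(2+1/h))^{-1/(A+1)}$. The theorem follows with $\gamma=A/(A+1)$.
\end{proof}

\section{The F\"oppl--von K\'arm\'an setting -- Proof of Theorem \ref{thm:2}}\label{sec:2}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Let $\Sigma=\R^2\setminus\{p_1,\dots,p_n\}$, let $(r_i,\theta_i)$ be polar coordinates about $p_i$, and put
\[
w_i=\tfrac12\Delta_i^2\,\theta_i\,(x-p_i)^\perp,\qquad\mathcal A=\sum_i\Delta_i^2\,\hat x_i^\perp\otimes\hat x_i^\perp=2\sym D\sum_iw_i .
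\]
The branches of $w_i$ differ by infinitesimal rigid motions. The membrane strain of $(u,v)$ is $-\cS z$, where $z=(u+\sum_iw_i,\ v)$.

On a small disc about $p_1$, the fields $w_i$ with $i\ne1$ have smooth branches and can be absorbed in $u$. After rescaling, the lower bound follows from \cite[Theorem 3]{O1}, which gives $\inf I_h\ge(2\pi\Delta_1^2-o(1))h^2|\log h|$ for a single central disclination.

For the upper bound, choose $r_0$ such that the discs $B(p_i,4r_0)$ are disjoint. Let $(u_0,v_0)$ be smooth on $\Sigma$, vanish outside the discs $B(p_i,3r_0)$, and equal the exact cone
\[
u_0=-\tfrac12\Delta_i^2(x-p_i)-\sum_{j\ne i}w_j,\qquad v_0=\Delta_ir_i
\]
on $B(p_i,2r_0)$. Let $z_0$ be the corresponding map.

Let $\phi$ vanish on $[0,r_0]$, equal $(r-r_0)^3$ just above $r_0$, and equal $r$ for $r\ge2r_0$, with $\phi$ smooth and $\phi'>0$ for $r>r_0$. Define $\omega=-(p_i+\phi(r_i)\hat x_i)$ on $B(p_i,2r_0)$, and $\omega=-x$ elsewhere. Let $\psi$ equal $(r_i-r_0)_+^2$ for $r_i\le\frac32r_0$, and cut it off smoothly within the discs $B(p_i,2r_0)$. Put $z=z_0\oplus(\psi,C_*\omega)$. By \eqref{eq:pert}, on $B(p_i,2r_0)$,
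\[
\cS z=(2C_*\phi'-\psi'^2)\,\hat x_i\otimes\hat x_i+\frac2{r_i}(C_*\phi+\Delta_i\psi)\,\hat x_i^\perp\otimes\hat x_i^\perp .
\]
Elsewhere $\cS z=\cS z_0+2C_*\id$, and $\cS z_0$ is bounded. For large $C_*$, the map $z$ is therefore $\Lambda$-slack with
\[
a=d=\min\big\{1,\ \min_i(r_i-r_0)_+\big\},
\]
and it is exact where $d=0$.

Theorem \ref{thm:3} with $V=B_2\cap\Sigma$ yields Lipschitz maps $(\hat u,\hat v)$ with $2\sym D\hat u+D\hat v\otimes D\hat v+\mathcal A=0$. The cones and $\mathcal A$ have only $0$-homogeneous singularities at the points $p_i$. Hence
\[
[D\hat v]_{h,B_2}^2+[\mathcal A]_{h,B_2}^2\le C|\log h| .
\]
The mollified pair $(\hat u_h,\hat v_h)$ has membrane strain
\[
D\hat v_h\otimes D\hat v_h-(D\hat v\otimes D\hat v)_h+\mathcal A-\mathcal A_h .
\]
Since $D\hat v$ is bounded, \eqref{eq:mol} gives $I_h(\hat u_h,\hat v_h)\le Ch^2|\log h|$.
\end{proof}

\end{document}
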